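\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\Dim}{\operatorname{Dim}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}

\begin{document}

\title[Galois decoupling and modular invariants]{Galois decoupling and the modular invariants of non-simple WZW models and cosets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the modular invariants of the product of a WZW model of large level with an arbitrary unitary RCFT. The two can be coupled only through simple currents, unless the global dimension of a simple WZW factor lies in the field generated by the global dimension of the second theory. The lower bound on the level does not depend on the second theory. It follows that the modular invariants of any semisimple affine algebra, taken at all levels together, form finitely many families, which can be listed by a finite computation. Applications to reductive algebras, cosets and $W$-algebra minimal models are given.
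\end{abstract}

\maketitle

\section{Introduction}

The torus partition function of a Rational Conformal Field Theory is encoded in a \emph{modular invariant}: a matrix $M$ of non-negative integers that commutes with the modular matrices $S$ and $T$ and has $M_{00}=1$. For Wess--Zumino--Witten models, the classification of these matrices began with the ADE theorem for $su(2)$ \cite{CIZ} and Gannon's theorem for $su(3)$ \cite{G3}. In both cases all but finitely many invariants come from simple currents and diagram automorphisms, a pattern expected to hold for each simple Lie algebra \cite{GPF,Gorth}.

Cosets and $W$-algebra minimal models, however, involve several affine factors at once. The invariants of a product are not determined by those of its factors, and a semisimple algebra may have infinitely many exceptional invariants \cite{G2}. Schellekens \cite{Sch} judged the general problem to be probably unsolvable, even if the simple case were settled. The known classifications concern small building blocks: sums of $su(2)$ with two summands or with almost coprime shifted levels \cite{G2}, abelian algebras and the $N=2$ minimal models \cite{GU1}, some diagonal cosets of low rank \cite{GW}, and the $W_3$ minimal models \cite{BG}. More is known about invariants that come from module categories. A simple algebra has only simple current extensions at large level \cite{Oc,Scho,GQS}, the generic module categories of type $A$ are classified \cite{EMG}, and extensions of a product obey a form of Goursat's lemma \cite{DNO}. These results use the multiplication of an algebra object, which a modular invariant need not possess \cite{GQS}.

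The purpose of this paper is to solve the non-simple problem up to a finite computation. We couple a semisimple WZW model $\W$ to an \emph{arbitrary} unitary RCFT $\B$. Suppose that the levels exceed a constant depending only on the Lie algebra, and that no simple factor of $\W$ has its global dimension in the field generated by that of $\B$. We show that $\W$ then enters any modular invariant of $\W\otimes\B$ only through simple currents and a diagram automorphism (Theorem~\ref{main}). Absorbing the factors of small level into $\B$, we deduce that the invariants of a semisimple algebra at \emph{all} levels form finitely many families (Theorem~\ref{all}). Taking for $\B$ a lattice theory, we obtain a complete list for reductive algebras at large level (Theorem~\ref{pointed}). A simple algebra with trivial $\B$ is included as a special case.

We use results from Bantay's work on the kernel of the modular representation \cite{Ban}. He applied the Galois action to a larger theory built from the given one, and found that Galois symmetries are themselves modular transformations, governed by the order of the Dehn twist. Here the Galois action is applied to $\W\otimes\B$. We choose a Galois automorphism that changes the global dimension of a factor of $\W$ but fixes that of $\B$. It carries $M_{00}$ to another entry equal to $1$. Now the entries of $M$ are correlations for a certain probability measure, and this entry is a case of equality in the Cauchy--Schwarz inequality. The equality spreads through the fusion ring and determines how $M$ acts on $\W$.

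\section{The Galois action}

We first collect the general facts that will be needed and fix the notation.

By a \emph{theory} we mean the modular data $(S,T)$ of a unitary modular tensor category. Thus $S$ is symmetric and unitary with $S_{0p}>0$, the matrix $T$ is diagonal with $T_{pp}=\e(h_p)T_{00}$, and $(ST)^3=S^2$. Here $\e(x)=\exp(2\pi ix)$. Put
\[
\chi_p(u)=\frac{S_{pu}}{S_{0u}},\qquad d_p=\chi_p(0),\qquad \Dim=S_{00}^{-2}.
\]
By Verlinde's formula, $\chi_p\chi_q=\sum_r N_{pq}^r\chi_r$ with non-negative integers $N_{pq}^r$. Also $\overline{\chi_p}=\chi_{p^*}$, $|\chi_p|\le d_p$ and $d_p\geq1$.

Let $N$ be the order of the Dehn twist $T$. The entries of $S$ lie in $\Q(\zeta_N)$. If the Galois automorphism $\sigma$ sends $\zeta_N$ to $\zeta_N^l$, there are a permutation $\pi_\sigma$ and signs $\varepsilon_\sigma$ such that
\begin{equation}\label{gal}
\sigma(S_{pq})=\varepsilon_\sigma(q)S_{p,\pi_\sigma q},
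\end{equation}
and the corresponding signed permutation matrix is
\begin{equation}\label{word}
G_\sigma=S^{-1}T^lST^{\hat l}ST^l,\qquad l\hat l\equiv1\pmod N .
\end{equation}
Eq.~\eqref{gal} is from \cite{dBG,CG}. The statement about $\Q(\zeta_N)$ and Eq.~\eqref{word} are from \cite{Ban}; for proofs in the categorical setting see \cite{NS,DLN}. In a product of theories $\pi_\sigma$ acts factor by factor. From Eq.~\eqref{gal},
\begin{equation}\label{orbit}
S_{\pi_\sigma0,u}=\pm\sigma(S_{0u})\ne0,\qquad d_{\pi_\sigma0}^2=\Dim/\sigma(\Dim).
\end{equation}

A modular invariant $M$ commutes with $G_\sigma$ by Eq.~\eqref{word}. As its entries are non-negative, this gives the selection rules of \cite{RTW,CG}:
\begin{equation}\label{parity}
M_{\pi_\sigma p,\pi_\sigma q}=M_{pq},\qquad M_{pq}\neq0\ \Rightarrow\ \varepsilon_\sigma(p)=\varepsilon_\sigma(q).
\end{equation}
In particular, if $M_{p0}\ne0$, then $\sigma(d_p)=S_{0,\pi_\sigma p}/S_{0,\pi_\sigma0}>0$ for every $\sigma$. In other words $d_p$ is totally positive.

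Give the pair of primaries $(u,v)$ the weight $S_{0u}M_{uv}S_{0v}$. The total weight is $M_{00}=1$, so this is a probability measure. Writing $\av{\cdot}$ for the expectation, the relation $M=SMS^{-1}$ becomes
\begin{equation}\label{corr}
M_{pq}=\av{\chi_p(u)\overline{\chi_q(v)}}.
\end{equation}
We will often use the following observation:
\begin{equation}\label{CS}
\av{|F|^2}=\av{|G|^2}=1,\quad\av{F\overline G}\ge1\quad\Longrightarrow\quad F=G\ \text{almost surely}.
\end{equation}

From now on $\g=\bigoplus_i\g_i$ is a fixed semisimple Lie algebra, and $\W=\bigotimes_i\W_i$ is its WZW theory at levels $k_i$.\footnote{The notation for affine modular data, and the standard facts used below, are collected in the Appendix.} The word \emph{bounded} and the symbol $\ll$ refer to effectively computable constants that depend on $\g$ alone. The levels are \emph{large} if all $k_i$ exceed such a constant. None of these constants depends on the second theory $\B$.

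\section{The vacuum column}

In this section we determine which primaries of $\W$ can couple to the vacuum. Only the following properties of the vacuum column will matter.

\begin{defn}
A vector $(v_\lambda)$ of non-negative integers, indexed by the primaries of $\W$, is \emph{admissible} if
\begin{enumerate}
\item $v_\lambda=\av{\chi_\lambda}$ for some probability measure on the primaries;
\item $v_\lambda\ne0$ implies that $h_\lambda\in\Z$ and that $d_\lambda$ is totally positive.
\end{enumerate}
\end{defn}

By unitarity of $S$, the measure gives the vacuum the positive mass
\begin{equation}\label{atom}
S_{00}^2\sum_\lambda v_\lambda d_\lambda .
\end{equation}
Passing to a marginal measure shows that the restriction of $v$ to a sum of some of the simple factors is again admissible. If $v$ is supported on currents, then Eq.~\eqref{curfus} gives
\begin{equation}\label{orth}
\av{\chi_\lambda\overline{\chi_\mu}}=\sum_{J\in\J}v_{J0}\,\delta_{\lambda,J\mu}.
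\end{equation}
In that case $\chi_\lambda$ has norm one for free $\lambda$, and the $\chi_\lambda$ with $\lambda$ low are orthonormal.

\begin{lem}\label{signs}
Let $\g$ be simple and $\epsilon=1/(4\dim\g)$. If $\lambda\ne0$ and $d_\lambda$ is totally positive, then $|\lambda|\gg\kappa^{1-\epsilon}$.
\end{lem}

\begin{proof}
Put $K=6\kappa$ and $X=6(\lambda+\rho,\theta)$. The numbers $6(\lambda+\rho,\alpha)$ and $6(\rho,\alpha)$, for $\alpha\in\Delta_+$, are integers strictly between $0$ and $K$. The largest is $X$, and it occurs once. Let $A$ be the set of those that occur an odd number of times. By Weyl's character formula, for $l$ coprime to $6n\kappa$ the $l$-th Galois conjugate of $d_\lambda$ is
\[
\prod_{\alpha\in\Delta_+}\frac{\sin(\pi l(\lambda+\rho,\alpha)/\kappa)}{\sin(\pi l(\rho,\alpha)/\kappa)}.
\]
It has the sign of $F(l)=\prod_{a\in A}\sin(\pi la/K)$.

Let $j$ be the least integer such that any $j$ consecutive integers include one coprime to $6n\kappa$. If $m$ has $w$ prime divisors, then by inclusion--exclusion any $L$ consecutive integers include at least $L\varphi(m)/m-2^w$ that are coprime to $m$. Hence $j\ll\kappa^{\epsilon/2}$. Put $\delta=jX/K$, and suppose that
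\begin{equation}\label{small}
4\delta\,|\Delta_+|\,(1+\log_2X)<1 .
\end{equation}

For $a\in A\setminus\{X\}$, the fraction $a/X$ has reduced denominator $X'>1$. As $m$ runs over the units modulo $X$, the fraction $ma/X$ runs uniformly over the $\varphi(X')$ reduced fractions with denominator $X'$, modulo $1$. The proportion lying within $\delta$ of an integer is at most $2\delta X'/\varphi(X')\le2\delta(1+\log_2X)$. So by Eq.~\eqref{small} there is an $m$ such that $ma/X$ is further than $\delta$ from $\Z$ for all $a\in A\setminus\{X\}$.

On the interval $|l-mK/X|\le j$, the factors of $F$ with $a\ne X$ therefore do not vanish. The factor with $a=X$ changes sign exactly once, at the midpoint. There is an integer coprime to $6n\kappa$ on each side of the midpoint, so $d_\lambda$ has a negative conjugate. Thus Eq.~\eqref{small} is false, and $|\lambda|\gg X\gg\kappa/(j\log\kappa)\gg\kappa^{1-\epsilon}$.
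\end{proof}

\begin{lem}\label{gap}
Let $v$ be admissible, and let $2h_i^\vee\le t_i\le k_i/2$. Suppose that $v_\lambda=0$ for every $\lambda\ne0$ such that $|\lambda|_i\le2t_i$ for all $i$. Then
\[
\sum_\lambda v_\lambda d_\lambda\ll\prod_i(\kappa_i/t_i)^{\dim\g_i}.
\]
\end{lem}

\begin{proof}
Put $\Phi=\sum d_\nu\chi_\nu$ and $V=\sum d_\nu^2$, both sums being over the $\nu$ with $|\nu|_i\le t_i$ for all $i$. The hypothesis makes these $\chi_\nu$ orthonormal, so $\av{|\Phi|^2}=V$. The vacuum alone contributes $V^2$ times the mass \eqref{atom}. Therefore
\[
\sum_\lambda v_\lambda d_\lambda\le(S_{00}^2V)^{-1}=\Bigl(\sum_\nu S_{0\nu}^2\Bigr)^{-1}.
\]
The last sum factorizes, so we may take $\g$ simple, of rank $r$. Let $u=\lfloor t/2h^\vee\rfloor$, and keep only the $u^r$ weights $\nu$ whose Dynkin labels lie in $[u,2u)$. They satisfy $u/3\le(\nu+\rho,\alpha)\le t\le\kappa/2$ for all $\alpha\in\Delta_+$. By Eq.~\eqref{KP}, the sum is $\gg(u/\kappa)^{r+2|\Delta_+|}\gg(t/\kappa)^{\dim\g}$.
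\end{proof}

\begin{lem}\label{light}
Every primary $\lambda$ can be written as $J\nu$ with $|\nu|_i\ll d_\lambda$ for all $i$. At large levels, a primary with $h_\lambda\in\Z$ and $d_\lambda\le\kappa_{\min}^{1/3}$ is a current.
\end{lem}

\begin{proof}
For the first claim we may take $\g$ simple. Let $x=\lambda+\rho$. Let $\delta_\alpha\ge1/6$ be the distance from $(x,\alpha)$ to $\kappa\Z$, and put $\delta=\max_\alpha\delta_\alpha$. By Eq.~\eqref{KP}, $d_\lambda\gg\prod_\alpha\delta_\alpha\gg\delta$.

Choose $\omega\in P^\vee$ with $|(x-\kappa\omega,\alpha)|\le\delta$ for all simple roots $\alpha$. The dominant Weyl conjugate $x'$ of $x-\kappa\omega$ has $(x',\theta)\ll\delta$. If $(x',\theta)\le\kappa$, then $x'$ lies in the closed alcove, so $x'=\nu+\rho$ with $\lambda\in\J\nu$. Otherwise $|\lambda|<\kappa\ll\delta$, and we take $\nu=\lambda$.

For the second claim, the first gives $0\le h_\nu\ll\kappa_{\min}^{-1/3}$, while Eq.~\eqref{curT} gives $2nh_\nu\in\Z$. At large levels this forces $h_\nu=0$, so $\nu=0$.
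\end{proof}

\begin{prop}\label{vac}
At large levels, every admissible vector is supported on currents.
\end{prop}

\begin{proof}
By Lemma~\ref{light} it is enough to show that $\sum v_\lambda d_\lambda\ll\kappa_{\min}^{1/4}$. For simple $\g$ this follows from Lemmas~\ref{signs} and~\ref{gap}, with $t$ a small multiple of $\kappa^{1-\epsilon}$.

In general we use induction on the number of simple factors. We claim that $v_\lambda=0$ for every $\lambda\ne0$ such that $|\lambda|_i<k_i/4$ for all $i$. Given this, Lemma~\ref{gap} with $t_i=\lfloor k_i/9\rfloor$ shows that $\sum v_\lambda d_\lambda$ is bounded.

Suppose that $v_\lambda\ge1$ for such a $\lambda$. Write $\g=\g_1\oplus\g'$ and $\lambda=(\nu,\nu')$, where the simple factor $\g_1$ is chosen so that $\nu\ne0$. By induction, Eq.~\eqref{orth} holds for $\g_1$ and for $\g'$ separately. So $\chi_\nu$ and $\chi_{\nu'}$ have norm one, and Eq.~\eqref{CS} gives $\chi_\nu=\overline{\chi_{\nu'}}$ almost surely.

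The adjoint weight $\theta$ of $\g_1$ occurs in $\nu\otimes\nu^*$, whence
\[
\av{\chi_\theta|\chi_{\nu'}|^2}=\av{\chi_\theta|\chi_\nu|^2}\ge1 .
\]
Thus $v_{(\theta,\eta)}\ge1$ for some constituent $\eta$ of $\nu'\otimes\nu'^*$. This $\eta$ is low, so Eq.~\eqref{CS} applies again and gives $\chi_\theta=\overline{\chi_\eta}$ almost surely. The vacuum has positive mass, so $d_\eta=d_\theta\le\dim\g_1$. Now $(\theta,\eta)$ has bounded quantum dimension and integral conformal weight. By Lemma~\ref{light} it is a current, which is absurd for a non-zero low weight.
\end{proof}

\begin{rem}
Lemma~\ref{gap} is the usual Christoffel bound for an atom of a measure. It takes the place of Ocneanu's lemma on induced modules \cite{Oc,Scho}, which Gannon combined with the Galois action in \cite{GQS}. The induction step is a numerical analogue of the Goursat lemma of \cite{DNO}.
\end{rem}

\section{The Galois orbit of the vacuum}

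Let $\B$ be any theory, with primaries $a,b,\dots$, and let $M$ be a modular invariant of $\W\otimes\B$. The levels are large throughout this section.

Write $x$ and $y$ for the $\W$-components of the random primaries $u$ and $v$ in Eq.~\eqref{corr}, and put
\[
M^\circ_{\lambda\mu}=M_{(\lambda,0),(\mu,0)}=\av{\chi_\lambda(x)\overline{\chi_\mu(y)}}.
\]
The vectors $(M^\circ_{\lambda0})$ and $(M^\circ_{0\lambda})$ are admissible. By Proposition~\ref{vac}, Eq.~\eqref{orth} therefore holds both for functions of $x$ and for functions of $y$. A \emph{positive combination} will mean a sum of functions $\chi_\lambda$ with non-negative integer coefficients.

\begin{lem}\label{match}
\begin{enumerate}
\item If $M^\circ_{\lambda\mu}\ne0$ and $\lambda,\mu$ are free, then $\chi_\lambda(x)=\chi_\mu(y)$ almost surely.
\item If $M^\circ_{\lambda\mu}\ne0$, then $d_\mu\le|\J|\,d_\lambda$.
\item Let $\Phi,\Psi$ be positive combinations with $\Phi(x)=\Psi(y)$ almost surely. If $\eta$ occurs in $\Phi$, then $M^\circ_{\eta\eta'}\ne0$ for some $\eta'$ occurring in $\Psi$.
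\end{enumerate}
\end{lem}

\begin{proof}
Part (1) follows from Eqs.~\eqref{CS} and \eqref{orth}. For (2), use $\sum_\mu d_\mu\overline{\chi_\mu(y)}=S_{00}^{-2}\delta_{y,0}$ to get
\[
\sum_\mu M^\circ_{\lambda\mu}d_\mu=S_{00}^{-2}\av{\chi_\lambda(x)\delta_{y,0}}\le d_\lambda S_{00}^{-2}\av{\delta_{y,0}}=d_\lambda\sum_{J}M^\circ_{0,J0}.
\]
Each $M^\circ_{0,J0}$ is at most $1$, because $|\chi_{J0}|=1$. For (3), note that $\langle\chi_\eta(x)\overline{\Psi(y)}\rangle=\langle\chi_\eta(x)\overline{\Phi(x)}\rangle$, and the right side is positive by Eq.~\eqref{orth}.
\end{proof}

Part (1) is a version of Gannon's lemma on primaries that are not fixed points \cite{GPF}.

So far nothing prevents all non-trivial rows of $M^\circ$ with small $\lambda$ from vanishing. This does happen, for instance when $\B=\W$ and $M$ exchanges the two factors. The Galois action excludes it under the hypothesis
\begin{equation}\label{hyp}
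\Dim\W_i\notin\Q(\Dim\B)\qquad\text{for every }i .
\end{equation}

\begin{prop}\label{rows}
If Eq.~\eqref{hyp} holds, then for every primary $\lambda\in Q$ the row $\lambda$ of $M^\circ$ is non-zero.
\end{prop}

\begin{proof}
Call a positive combination $\Phi$ \emph{transported} if $\Phi(x)=\Psi(y)$ almost surely for some positive combination $\Psi$. Let $\mathcal S$ be the set of primaries that occur in transported combinations. Products and complex conjugates of transported combinations are transported, so $\mathcal S$ is closed under fusion and conjugation. By Lemma~\ref{match}(3), it suffices to show that $\mathcal S$ contains all primaries in $Q$.

Fix $i$, and choose $\sigma$ that fixes $\Dim\B$ and moves $\Dim\W_i$. Let $(\mu,b)$ be the image of the vacuum under $\pi_\sigma$. By Eq.~\eqref{orbit}, we have $d_b=1$ and $d_{\mu_i}>1$, and $S_{\mu\lambda}\neq0$ for all $\lambda$.

The last property shows that $\mu$ is free. Indeed, if $J\mu=\mu$, then Eq.~\eqref{curS} gives $(\omega_J,\lambda)\in\Z$ for all primaries $\lambda$. These include the fundamental weights, so $J=0$. Hence $\chi_\mu(x)$ and $\chi_\mu(y)$ have norm one.

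By Eqs.~\eqref{parity} and \eqref{corr}, and because $|\chi_b|\le1$,
\[
1=M_{00}=M_{(\mu,b),(\mu,b)}\le\av{|\chi_\mu(x)|\,|\chi_\mu(y)|}.
\]
Eq.~\eqref{CS} now gives $|\chi_\mu(x)|=|\chi_\mu(y)|$ almost surely, so $|\chi_\mu|^2$ is transported.

Consequently $\mathcal S$ contains every constituent of the fusion product of $\mu_i$ and $\mu_i^*$, regarded as a weight of $\g$ that vanishes on the other factors. As $\mu_i$ is free, the only current among these is $0$, with multiplicity one. As $d_{\mu_i}>1$, there is another constituent. By Sawin's theorem (see the Appendix), $\mathcal S$ contains all primaries of $\W_i$ in the root lattice. This holds for each $i$, and $\mathcal S$ is closed under fusion.
\end{proof}

\begin{prop}\label{support}
If Eq.~\eqref{hyp} holds, there is a level-preserving diagram automorphism $C$ such that
\[
M_{(\lambda,a),(\mu,b)}\ne0\quad\Longrightarrow\quad\mu\in C\J\lambda .
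\]
\end{prop}

\begin{proof}
Put $t=2n^2\max_ih_i^\vee$, and let $U$ be the set of dominant $\eta\in Q$ with $|\eta|_i\le t$ for all $i$. Every weight that we construct will be bounded, hence low, and its fusion products will be ordinary tensor products.

Take $\lambda=4t\rho\in Q$. For $\eta\in U$, the weights of the module with highest weight $\eta$ include $0$, and their Dynkin labels are at most $3t$ in absolute value. By the Brauer--Klimyk formula, $\lambda$ occurs in $\eta\otimes\lambda$. So $\eta$ occurs in $\lambda\otimes\lambda^*$.

By Proposition~\ref{rows}, $M^\circ_{\lambda\mu}\ne0$ for some $\mu$. By Lemmas~\ref{match}(2) and~\ref{light}, $\mu=J\nu$ with $\nu$ bounded. Lemma~\ref{match}(1) then gives $|\chi_\lambda(x)|^2=|\chi_\nu(y)|^2$ almost surely. Applying parts (3) and (1) of the same lemma, we find for each $\eta\in U$ a bounded dominant weight $\gamma(\eta)\in Q$ such that
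\begin{equation}\label{gamma}
M^\circ_{\eta,\gamma(\eta)}\ne0,\qquad\chi_\eta(x)=\chi_{\gamma(\eta)}(y)\quad\text{almost surely}.
\end{equation}
It is unique, by the orthonormality of low weights. Commutation with $T$ gives $h_{\gamma(\eta)}\equiv h_\eta$ modulo $1$. Both numbers lie in $[0,1)$, so they are equal.

Suppose that $\eta$, $\eta'$ and $\eta+\eta'$ lie in $U$. Multiplying the identities \eqref{gamma} and using orthonormality, we see that $\gamma$ maps the constituents of $\eta\otimes\eta'$ onto those of $\gamma(\eta)\otimes\gamma(\eta')$. The sum of the highest weights is the unique constituent of largest conformal weight. Therefore
\[
\gamma(\eta+\eta')=\gamma(\eta)+\gamma(\eta').
\]

Let $C$ be the linear map with $C(n\Lambda_j)=\gamma(n\Lambda_j)$ for all fundamental weights $\Lambda_j$. Let $\Omega$ be the set of dominant weights in $Q$ whose Dynkin labels are at most $n$; it generates the monoid of dominant weights in $Q$. For $\eta\in\Omega$ we have $n\eta\in U$, so additivity gives $n\gamma(\eta)=\gamma(n\eta)=C(n\eta)$. Thus $\gamma=C$ on $\Omega$.

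The quadratic polynomial $h_{C\xi}-h_\xi$ vanishes at $0$, at each $n\Lambda_j$, and at each $n(\Lambda_j+\Lambda_{j'})$, including $j=j'$. So it vanishes identically, and $C$ is an isometry of the form $\sum_i(\cdot,\cdot)_i/\kappa_i$. It maps the Weyl chamber into itself and $Q$ into itself. Being an isometry, it maps both onto themselves. It therefore permutes the simple roots, which are the primitive inward normals to the walls. Hence $C$ is a diagram automorphism. Comparing the lengths of long roots shows that it preserves the levels.

The characters $\ch_\eta$ with $\eta\in\Omega$ generate the representation ring of the adjoint group, by induction on the dominance order. So by Eq.~\eqref{gamma}, all characters of the adjoint group agree on $t_x$ and $t_{C^{-1}y}$, almost surely. These elements are then conjugate in the adjoint group, which means that $C^{-1}y\in\J x$. Finally, every non-zero entry of $M$ has positive probability.
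\end{proof}

\section{The modular invariants of a product}

Consider the finite abelian group $\E=\J\times P/Q$, of order $|\J|^2$. For $z=(J,c)\in\E$ put
\[
q(z)=\tfrac12\sum_ik_i(\omega_J,\omega_J)_i+(\omega_J,c)\in\Q/\Z .
\]
This quadratic form depends on the levels only modulo $2n$. Its bilinear form is
\[
\beta(z,z')=\sum_ik_i(\omega_J,\omega_{J'})_i+(\omega_J,c')+(\omega_{J'},c),
\]
which is non-degenerate. Define matrices indexed by the primaries of $\W$ by
\[
(Z_z)_{\lambda\mu}=\delta_{[\lambda],c}\,\delta_{\mu,J\lambda}.
\]

\begin{lem}\label{weil}
At all levels,
\[
T^{-1}Z_zT=\e(q(z))Z_z,\qquad SZ_zS^{-1}=\frac1{|\J|}\sum_{z'\in\E}\e(\beta(z,z'))Z_{z'} .
\]
\end{lem}

\begin{proof}
The first relation is Eq.~\eqref{curT}. For the second, Eq.~\eqref{curS} gives
\[
(SZ_zS^{-1})_{\lambda\mu}=\e((\omega_J,\mu))\sum_{[\nu]=c}S_{\lambda\nu}\overline{S_{\nu\mu}} .
\]
Insert $\delta_{[\nu],c}=|\J|^{-1}\sum_{J'}\e((\omega_{J'},c-\nu))$ and use Eq.~\eqref{curS} again. The result is
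\[
\frac1{|\J|}\sum_{J'}\e\bigl((\omega_J,\mu)+(\omega_{J'},c)\bigr)\,\delta_{\mu,J'\lambda}.
\]
It remains to substitute the class of $J'\lambda$ from Eq.~\eqref{curT}.
\end{proof}

For a primary $\eta\in Q$, let $D_\eta$ be the diagonal matrix with entries $\chi_\eta(x)$. The matrix $F_\eta=SD_\eta S^{-1}$ has entries $N_{\eta\lambda}^\mu$. Say that a matrix $K$ \emph{respects orbits} if $K_{\lambda\mu}\ne0$ implies $\mu\in\J\lambda$. Such a matrix commutes with $D_\eta$, because $\chi_\eta(Jx)=\chi_\eta(x)$. By Lemma~\ref{weil} the span of the $Z_z$ is stable under conjugation by $S$, so each $Z_z$ commutes with $F_\eta$ as well.

\begin{lem}\label{comm}
At large levels, a matrix $K$ that respects orbits and commutes with all $F_\eta$, $\eta\in Q$, has a unique expression $K=\sum_zX_zZ_z$ with scalars $X_z$. Each $X_z$ is an entry of $K$.
\end{lem}

\begin{proof}
Let $\Omega_0$ be the set of dominant weights whose Dynkin labels are less than $n$. It meets every class in $P/Q$. If $\nu,\nu'\in\Omega_0$ lie in the same class, then $\eta=\nu'+\nu^*$ lies in $Q$, and $N_{\eta\nu}^{\nu'}>0$. All constituents of $\eta\otimes\nu$ are low. So the $(\nu,J\nu')$ entry of the equation $F_\eta K=KF_\eta$ reads
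\[
N_{\eta\nu}^{\nu'}K_{\nu',J\nu'}=K_{\nu,J\nu}N_{\eta\nu}^{\nu'} .
\]
We may therefore define $X_{(J,[\nu])}=K_{\nu,J\nu}$ for $\nu\in\Omega_0$. This is the only choice for which the rows of $K'=K-\sum X_zZ_z$ indexed by $\Omega_0$ vanish.

Since $K'$ commutes with the $F_\eta$, it also annihilates the rows of $F_\eta$ indexed by $\Omega_0$. These rows span the whole space. Indeed, any primary is $\lambda=\nu+\eta$ with $\nu\in\Omega_0$ and $\eta\in nP$ dominant, and $\eta\otimes\nu$ is the sum of $\lambda$ and of primaries lower in the dominance order. Hence $K'=0$.
\end{proof}

We identify a diagram automorphism $C$ with the permutation matrix $C_{\lambda\mu}=\delta_{\mu,C\lambda}$.

\begin{thm}\label{main}
For each semisimple $\g$ there is an effectively computable $k_0$ with the following property. Let $k_i\ge k_0$ for all $i$, and let $\B$ be any theory such that $\Dim\W_i\notin\Q(\Dim\B)$ for all $i$. Then the modular invariants of $\W\otimes\B$ are exactly the matrices
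\begin{equation}\label{form}
M=\sum_{z\in\E}Z_zC\otimes X_z .
\end{equation}
Here $C$ is a level-preserving diagram automorphism, and the $X_z$ are matrices of non-negative integers, indexed by the primaries of $\B$, such that $X_0(0,0)=1$ and
\begin{gather}
X_z(a,b)\ne0\quad\Longrightarrow\quad q(z)-h_a+h_b\in\Z,\label{XT}\\
X_z=\frac1{|\J|}\sum_{z'\in\E}\e(\beta(z,z'))\,S_\B X_{z'}S_\B^{-1}.\label{XS}
\end{gather}
Both $C$ and the $X_z$ are determined by $M$.
\end{thm}

\begin{proof}
By Lemma~\ref{weil}, any matrix of the stated form is a modular invariant. This direction holds at all levels and for all $\B$.

Conversely, let $M$ be a modular invariant, and take $C$ from Proposition~\ref{support}. Then $M'=M(C^{-1}\otimes1)$ is a modular invariant, and its blocks $M'_{(\cdot,a),(\cdot,b)}$ respect orbits. So $M'$ commutes with $D_\eta\otimes1$ for $\eta\in Q$. It commutes with $S\otimes S_\B$, hence also with $F_\eta\otimes1$. Lemma~\ref{comm}, applied to each block, gives Eq.~\eqref{form} with unique non-negative integer matrices $X_z$. By Lemma~\ref{weil} and the linear independence of the $Z_z$, commutation with $T$ and $S$ is equivalent to Eqs.~\eqref{XT} and \eqref{XS}. Finally, for $\eta\in\Omega$, the only low weight $\mu$ with $M^\circ_{\eta\mu}\ne0$ is $C\eta$. This determines $C$.
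\end{proof}

\begin{rem}\label{finite}
Eqs.~\eqref{XT} and \eqref{XS} involve the levels only modulo $2n$. They have finitely many solutions. Indeed, compare Eq.~\eqref{XS} with its own $(0,0)$ entry at $z=0$, using $|\chi_a|\le d_a$. This gives $X_z(a,b)\le d_ad_b$.
\end{rem}

The hypothesis on $\B$ cannot be dropped, as the exchange of factors in $\W\otimes\W$ shows. It can, however, be checked from the Dehn twist alone.

\begin{lem}\label{field}
There is an effectively computable positive integer $c_0$, depending only on $\g$, such that $\Dim\W_i\in\Q(\zeta_N)$ implies that $\kappa_i$ divides $c_0N$.
\end{lem}

\begin{proof}
We may take $\g$ simple. Let $l\equiv1\pmod N$ be coprime to $6\kappa$. The corresponding automorphism fixes $S_{00}^2$, so Eq.~\eqref{KP} gives
\[
\prod_{\alpha\in\Delta_+}\frac{\sin^2(\pi l(\rho,\alpha)/\kappa)}{\sin^2(\pi(\rho,\alpha)/\kappa)}=1 .
\]
Every factor is $\gg1$, so every factor is bounded. For a long simple root this says that $|\sin(\pi l/\kappa)|\ll1/\kappa$. Hence $l$ lies in a bounded number of classes modulo $\kappa$.

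Put $D=\gcd(N,\kappa)$. The integers $l$ represent all units modulo $\kappa$ that are congruent to $1$ modulo $D$, and there are $\varphi(\kappa)/\varphi(D)\ge\varphi(\kappa/D)$ of these. So $\kappa/D$ is bounded.
\end{proof}

Since the entries of $S_\B$ lie in the cyclotomic field given by the order of $T_\B$, we obtain the following.

\begin{cor}\label{twist}
Let the Dehn twist of $\B$ have order $N$. The conclusion of Theorem~\ref{main} holds whenever all $k_i\ge k_0$ and no $\kappa_i$ divides $c_0N$.
\end{cor}

We can now remove the assumption that the levels are large.

\begin{thm}\label{all}
For each semisimple $\g$ there is an effectively computable $K$ with the following property. For any choice of levels, the simple factors can be divided so that $\W=\W'\otimes\W''$, all levels in $\W''$ are at most $K$, and the following holds. For every theory $\B_0$ of rational global dimension, the modular invariants of $\W\otimes\B_0$ are given by Theorem~\ref{main}, applied to $\W'$ and $\B=\W''\otimes\B_0$.

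In particular, the modular invariants of $\W$ at all levels form finitely many families, which can be listed by a finite computation. Their number at any one level is bounded in terms of $\g$.
\end{thm}

\begin{proof}
Let $\g$ have $s$ simple factors. Let $K_0$ be the largest of the constants $k_0$ attached to sums of some of them, and put
\[
K_{m+1}=c_0\prod_{i=1}^s24n(K_m+h_i^\vee),\qquad K=K_s .
\]
One of the intervals $(K_m,K_{m+1}]$ with $0\le m\le s$ contains none of the levels. Put into $\W''$ the factors of level at most $K_m$, and the others into $\W'$. Either part may be empty. The Dehn twist of $\W''$ has order $N\le K_{m+1}/c_0$, and $\Dim\B\in\Q(\zeta_N)$. Every factor of $\W'$ has $\kappa_i>c_0N$, so Eq.~\eqref{hyp} holds by Lemma~\ref{field}. This proves the first assertion.

Now let $\B_0$ be trivial. A \emph{family} is specified by the division of the factors, the levels of $\W''$, the levels of $\W'$ modulo $2n$, a diagram automorphism $C$ of the Lie algebra of $\W'$, and a solution $(X_z)$. By Remark~\ref{finite} there are finitely many such data, and they can be enumerated. Each gives a modular invariant, by Eq.~\eqref{form}, at all $C$-invariant levels in the prescribed residue classes. We have just seen that every invariant arises in this way.
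\end{proof}

Lastly, suppose that $\B$ is \emph{pointed}, as the theory of any even lattice is. Its primaries then form an abelian group $A$, on which $h$ is a non-degenerate quadratic form. If $\beta_A$ is the associated bilinear form, then $(S_\B)_{ab}=|A|^{-1/2}\e(-\beta_A(a,b))$. Equip $\mathcal G=\E\times A\times A$ with the quadratic form $q(z)-h_a+h_b$. A subgroup $L\subseteq\mathcal G$ is \emph{Lagrangian} if this form vanishes on it and $L=L^\perp$.

\begin{thm}\label{pointed}
Let the levels exceed an effectively computable constant depending only on $\g$, and let $\B$ be any pointed theory. The modular invariants of $\W\otimes\B$ correspond bijectively to the pairs $(C,L)$, where $C$ is a level-preserving diagram automorphism and $L\subseteq\mathcal G$ is Lagrangian. Explicitly,
\[
M_{(\lambda,a),(\mu,b)}=\#\{J\in\J\ :\ CJ\lambda=\mu,\ \ ((J,[\lambda]),a,b)\in L\}.
\]
\end{thm}

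\begin{proof}
Since $\Dim\B=|A|$, Eq.~\eqref{hyp} holds at large levels by Lemma~\ref{field} with $N=1$. Regard $X_z(a,b)$ as a function $X$ on $\mathcal G$, and let $\tilde\beta$ be the bilinear form of $\mathcal G$. Eq.~\eqref{XS} becomes
\[
X(g)=|\mathcal G|^{-1/2}\sum_{g'}\e(\tilde\beta(g,g'))X(g').
\]
As $X(0)=1$, we get $X(g)\le1$, with equality exactly when $g$ is orthogonal to the support $L$ of $X$. So $X$ is the indicator function of $L$, and $L=L^\perp$ is a subgroup. It is Lagrangian by Eq.~\eqref{XT}. Conversely, the indicator function of a Lagrangian subgroup satisfies both equations.
\end{proof}

\begin{rem}
For $C=1$ these are the simple current invariants constructed by Kreuzer and Schellekens \cite{KS}. For $\g=0$ the classification is Gannon's \cite{GU1}.
\end{rem}

\section{Examples}

The simplest case is a sum of copies of $G_2$, $F_4$ and $E_8$, where $\E$ is trivial. Under the hypotheses of Theorem~\ref{main}, every modular invariant of $\W\otimes\B$ is then the tensor product of a permutation of identical factors of $\W$ with a modular invariant of $\B$.

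Next take $\g=su(2)^{\oplus s}$ with large even levels and trivial $\B$. The form $q$ is the split quadratic form on $\mathbb F_2^{2s}$, so the number of modular invariants is
\[
\prod_km_k!\ \prod_{j=0}^{s-1}(2^j+1),
\]
where $m_k$ is the number of factors of level $k$. No condition on common divisors of the shifted levels is needed, in contrast to \cite{G2}. For $s=1$ we recover the series $A$ and $D$.

The modular data of a coset $G/H$ is built from $\W_G\otimes\overline{\W_H}$, where the bar denotes complex conjugation. When field identification is by simple currents without fixed points, the invariants of the coset form a subset of those of this product; see \cite{GW,GU1}. Exchanging the row and column indices of $H$ turns the latter into the invariants of $\W_G\otimes\W_H$. Abelian factors of $H$ can be placed in $\B_0$. So Theorem~\ref{all} describes the invariants of $\W_G\otimes\overline{\W_H}$ at all levels, and Theorem~\ref{pointed} lists them at large levels. For instance, the Kazama--Suzuki model on $\mathbb{CP}^m$, $m\ge2$, is built from
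\[
su(m+1)_k\otimes so(2m)_1\otimes\overline{su(m)_{k+1}}\otimes\overline{u(1)} .
\]
The second and fourth factors are pointed, so Theorem~\ref{pointed} applies with $\g=su(m+1)\oplus su(m)$. It does not matter that these two summands have the same shifted level.

Finally, consider the minimal models $W_m(p,p')$ with coprime $p<p'$, unitary or not. Beltaos and Gannon \cite{BG} put their modular invariants in bijection with a specified subset of those of $su(m)_{p-m}\otimes su(m)_{p'-m}$, and completed the classification for $m=3$. Take the first factor as $\B$. The order of its Dehn twist divides $24mp$, and $p'$ can divide $24c_0mp$ only if it divides $24c_0m$. So Corollary~\ref{twist} applies for all large $p'$, whatever the value of $p$. Thus, for each $m$ and all but finitely many pairs $(p,p')$, the factor of larger level enters only through simple currents and charge conjugation. If $p$ is large as well, Theorem~\ref{pointed} gives all invariants of the product. This extends to every $m$ the familiar fact that one of the two diagrams labelling a Virasoro minimal model is of type $A$.

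\section{Summary}

A Galois automorphism that distinguishes the global dimensions of two theories severely limits the ways in which they can be combined. If one of them is a WZW model of large level, only simple currents can couple it to the other, and the remaining equations see the level only through a residue class. This reduces the classification for each semisimple algebra, at all levels, to a finite problem. It settles the classification outright for reductive algebras whose non-abelian levels are large.

The finite problem itself has not been solved here. Our constants $k_0$ and $K$ are effective, but they are far too large for a computer search, and good estimates would be valuable. We have also not addressed which solutions of Eqs.~\eqref{XT} and \eqref{XS} belong to actual conformal field theories.

Two extensions suggest themselves. One is to allow non-unitary $\B$, for which Eq.~\eqref{corr} no longer involves a positive measure. The other is to understand the excluded case $\Dim\W_i\in\Q(\Dim\B)$ for general $\B$. In view of \cite{DNO}, one may ask whether an invariant that is not of the form \eqref{form} forces an extension of $\B$ to contain part of the fusion rules of $\W_i$.

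\section{Appendix}

Here we recall the properties of affine modular data used in the text. See \cite{Kac}, and the summaries in \cite{GPF,GQS}.

On each simple factor the invariant form is normalized so that long roots have square length $2$. We write $P,Q,P^\vee,Q^\vee$ for the weight, root, coweight and coroot lattices, $\Delta_+$ for the positive roots, and $\rho$ for the Weyl vector. The class of $\lambda$ in $P/Q$ is $[\lambda]$. Let $n$ be the exponent of $P/Q^\vee$. Then $n(\lambda,\mu)$ and $6(\lambda,\alpha)$ are integers for $\lambda,\mu\in P$ and $\alpha\in\Delta_+$.

Let $\theta_i$ and $h_i^\vee$ be the highest root and the dual Coxeter number of $\g_i$. Put $\kappa_i=k_i+h_i^\vee$, $\kappa_{\min}=\min_i\kappa_i$ and $|\lambda|_i=(\lambda,\theta_i)$. The primaries of $\W$ are the dominant weights with $|\lambda|_i\le k_i$ for all $i$. The index $i$ is dropped when $\g$ is simple. In that case
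\begin{equation}\label{KP}
S_{0\mu}=|P/\kappa Q^\vee|^{-1/2}\prod_{\alpha\in\Delta_+}2\sin\frac{\pi(\mu+\rho,\alpha)}{\kappa},\qquad\chi_\lambda(\mu)=\ch_\lambda(t_\mu),
\end{equation}
where $\ch_\lambda$ is the Weyl character and $t_\mu=\exp(-2\pi i(\mu+\rho)/\kappa)$. The conformal weight is $h_\lambda=(\lambda,\lambda+2\rho)/2\kappa$, and the order of $T$ divides $24n\kappa$. For semisimple $\g$ one takes tensor products. If $|\lambda|_i+|\mu|_i\le k_i$ for all $i$, the fusion product of $\lambda$ and $\mu$ is the ordinary tensor product $\lambda\otimes\mu$, and its constituents $\nu$ satisfy $|\nu|_i\le|\lambda|_i+|\mu|_i$.

The group $\J=P^\vee/Q^\vee$ is dual to $P/Q$ and acts on the primaries. Let $\omega_J\in P^\vee$ represent $J$. On each factor, $J\lambda+\rho$ is the point of the fundamental alcove equivalent to $\lambda+\rho+\kappa\omega_J$ under the Weyl group and translations by $\kappa Q^\vee$. The primaries $J0$ are the simple currents, called \emph{currents} for short. One has
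\begin{gather}
S_{J\lambda,\mu}=\e(-(\omega_J,\mu))\,S_{\lambda\mu},\label{curS}\\
N_{J\lambda,\mu}^{J\nu}=N_{\lambda\mu}^\nu,\qquad N_{\lambda\mu^*}^{J0}=\delta_{\lambda,J\mu},\label{curfus}\\
h_{J\lambda}-h_\lambda\equiv\tfrac12\sum_ik_i(\omega_J,\omega_J)_i+(\omega_J,\lambda)\pmod1,\qquad[J\lambda]=[\lambda]+\Bigl[\sum_ik_i\omega_{J,i}\Bigr].\label{curT}
\end{gather}

A primary is \emph{free} if no $J\ne0$ fixes it, and \emph{low} if $|\lambda|_i<k_i/2$ for all $i$. An element $J\ne0$ permutes the affine Dynkin labels and moves the affine node of some factor, on which $|J\lambda|_i\ge k_i-|\lambda|_i$. So it sends low weights to weights that are not low. In particular, low weights are free and lie in distinct $\J$-orbits.

An automorphism of the Dynkin diagram of $\g$ is \emph{level-preserving} if it sends each simple factor to one of the same level. Its permutation matrix then commutes with $S$ and $T$.

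Finally, we use the following consequence of Sawin's classification of closed subsets of the Weyl alcove \cite{Saw}. If $\g$ is simple and $k\ge3$, a set of primaries closed under fusion and conjugation either consists of currents or contains every primary in $Q$.

\end{document}
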